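\documentclass[letterpaper,DIV=14]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\bt}{\boldsymbol{\tau}}
\newcommand{\bg}{\boldsymbol{g}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bm}{\boldsymbol{m}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\DeclareMathOperator{\tr}{Tr}

\begin{document}
\title{The Almeida--Thouless line of the XY, Heisenberg\\ and general $O(n)$ spin glass in a random field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the replica-symmetric phase of the Sherrington--Kirkpatrick model with $n$-component unit spins in an isotropic Gaussian field, for every $n\ge2$, every temperature and every field strength. Its boundary is the Almeida--Thouless line predicted by Sharma and Young. For $n\ge3$ this line meets the zero-temperature axis at $h_c=1/\sqrt{n(n-2)}$, and we prove that $h_c$ is the exact threshold for the replica-symmetric formula for the ground-state energy. The results hold for the original model, whose self-overlap is neither constrained nor corrected. The proof adapts the conditional second moment analysis via Hopfield models that Manai and Warzel developed for quantum glasses. A new single-spin inequality excludes anisotropic self-overlaps.

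\medskip\noindent
{\small\textbf{Keywords:} Vector spin glass, Almeida--Thouless line, replica symmetry, ground-state energy}
\end{abstract}

\tableofcontents

\section{Motivation}

The vector version of the Sherrington--Kirkpatrick (SK) model \cite{AJKT78} has spins $\bs=(\sigma_1,\dots,\sigma_N)$ on the unit sphere of $\R^n$. The cases $n=2$ and $n=3$ are the XY and the Heisenberg spin glass. The spins interact through
\begin{equation}\label{eq:U}
U(\bs)\coloneqq\frac12\sum_{i,j=1}^N J_{ij}\,\sigma_i\cdot\sigma_j ,
\end{equation}
where $J$ is a GOE matrix. That is, $J$ is symmetric, and its entries with $i\le j$ are independent centered Gaussians of variance $(1+\delta_{ij})/N$. Let $\omega$ be the uniform probability measure on the sphere, and let $g_1,\dots,g_N$ be independent standard Gaussian vectors in $\R^n$. At inverse temperature $\beta>0$ and field strength $h\ge0$, the partition function and the pressure are
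\begin{equation}\label{eq:Z}
Z_N\coloneqq\int \exp\Big(\beta U(\bs)+\beta h\sum_{i=1}^N g_i\cdot\sigma_i\Big)\,\omega^{\otimes N}(d\bs),
\qquad F_N\coloneqq\frac1N\,\E\ln Z_N .
\end{equation}

For Ising spins, de Almeida and Thouless (AT) predicted the line in the field--temperature plane at which replica symmetry breaks \cite{AT78}. Toninelli proved the instability below this line \cite{Ton02}. Replica symmetry above it was proved by W.-K.~Chen for Gaussian fields \cite{Ch21}, and recently by Lopatto for uniform fields \cite{L26}, see also \cite{KN26}.

For vector spins, a uniform field leaves a rotation symmetry, which is expected to break on the Gabay--Toulouse line \cite{GT81}. The random field in \eqref{eq:Z} leaves no such symmetry. Sharma and Young \cite{SY10} found by the replica method that this model has an AT line for every $n$. Their line has a feature that is absent for Ising spins: if $n\ge3$, it ends at a finite field at zero temperature. This endpoint serves as a mean-field model for the soft vibrational modes of glasses \cite{FNPR22}.

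To our knowledge, the line has not been established for any $n\ge2$. Replica symmetry is known for vector spins at sufficiently high temperature \cite{FZ87,Tou98,Tal11}. Panchenko's Parisi formula \cite{Pan18} holds at all temperatures, but two of its features obstruct the arguments known for Ising spins. To describe them, we regard configurations as $N\times n$ matrices and introduce the replica overlap and the self-overlap,
\[
R_N[\bs,\bs']\coloneqq\frac1N\,\bs^{T}\bs',\qquad Q_N[\bs]\coloneqq R_N[\bs,\bs],
\qquad\text{so that}\quad \E\,U(\bs)U(\bs')=\frac N2\|R_N\|_2^2 .
\]
Here $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

First, the Parisi formula contains an infimum over matrix-valued paths, and this is not known to be a convex problem. Second, it contains a supremum over the self-overlap, which need not inherit the symmetry of the model. In the Potts glass with many colors it does not \cite{Mou24}, although it does at high temperature \cite{Kim26}. Nor can this supremum be handled by annealing. At $h=0$ and $\beta=n$, restricting all spins to the caps $s_1^2\ge1/2$ gives $N^{-1}\ln\E Z_N\ge n^2/16-O(n)$, whereas the pressure will turn out to be $n/4$.

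Manai and Warzel \cite{MW26} recently located the glass transition of a quantum SK model from which the self-overlap has been subtracted, in the manner of \cite{HBC24}. Their idea is to freeze one replica in the second moment. The other replica then sees a Hopfield model whose patterns are the frozen spins. This model is controlled by Jensen's inequality, because the single-spin pressure is concave in the \emph{square} of the field. We use both parts of this idea. The frozen replica yields the lower bound on the pressure. The concavity, extended to anisotropic spins, removes the supremum over the self-overlap.

\section{The vector spin glass in a random field}

Throughout, $n\ge2$, and $z,z'$ are independent standard Gaussian vectors in $\R^n$. Scalars are identified with multiples of the identity matrix, and $\|\cdot\|$ is the operator norm.

\subsection{Replica-symmetric functional}

A single spin in a field $v\in\R^n$ is described by
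\[
\Lambda(v)\coloneqq\ln\int e^{v\cdot s}\,\omega(ds),\qquad \mu_v(ds)\coloneqq e^{v\cdot s-\Lambda(v)}\,\omega(ds).
\]
The mean of $\mu_v$ is $m(v)=\ell(|v|)\,v/|v|$, where $\ell=I_{n/2}/I_{n/2-1}$ is a ratio of modified Bessel functions. With $r=|v|$, the covariance matrix $C(v)$ has the eigenvalue $\ell'(r)$ once and the eigenvalue $\ell(r)/r$ with multiplicity $n-1$. We set
\[
\alpha(r)\coloneqq\tr C(v)^2=\ell'(r)^2+(n-1)\,\ell(r)^2/r^2 .
\]
The following facts are classical.

\begin{lemma}\label{lem:ell}
The functions $\ell'(r)$ and $\ell(r)/r$ are positive and strictly decreasing on $(0,\infty)$. Hence $\alpha$ is strictly decreasing, and $\Lambda(v)$ is a strictly concave function of $|v|^2$.
\end{lemma}

The replica-symmetric functional is
\begin{equation}\label{eq:RS}
\cP(x)\coloneqq\E\,\Lambda\big(\beta\sqrt{h^2+x}\;z\big)+\frac{n\beta^2}{4}\Big(\frac1n-x\Big)^2,\qquad x\in[0,1/n].
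\end{equation}
We write $q$ for its minimizer and put
\begin{equation}\label{eq:A}
\chi\coloneqq\frac1n-q,\qquad k\coloneqq\beta^2(h^2+q),\qquad V\coloneqq\sqrt k\,z,\qquad
\cA\coloneqq\frac{\beta^2}{n}\,\E\,\alpha(|V|).
\end{equation}
For $c\in[0,q]$, let $V_c$ be jointly Gaussian with $V$, with the same law as $V$ and with $\E\,VV_c^T=\beta^2(h^2+c)$. By rotation invariance, $\E\,m(V)m(V_c)^T$ is a scalar, which we call $\Upsilon(c)$.

\begin{lemma}\label{lem:RS}
\begin{enumerate}
\item The minimizer $q$ is unique. It vanishes if and only if $h=0$ and $\beta\le n$. Moreover,
\begin{equation}\label{eq:fix}
\E\,|m(V)|^2=nq,\qquad \E\,C(V)=\chi,\qquad \beta\chi\le1 .
\end{equation}
\item If $q>0$, then $\Upsilon$ is non-negative, increasing and strictly convex, with $\Upsilon(q)=q$ and $\Upsilon'(q)=\cA$.
\item There is $h_{AT}(\beta)\in[0,\infty)$ such that $\cA\le1$ if and only if $h\ge h_{AT}(\beta)$. It vanishes exactly for $\beta\le n$, and
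\[
\lim_{\beta\to\infty}h_{AT}(\beta)=h_c\coloneqq\frac1{\sqrt{n(n-2)}}\qquad(h_c=\infty\text{ for }n=2).
\]
\end{enumerate}
\end{lemma}

Both lemmas are proved in Appendix~\ref{app}.

\subsection{The Almeida--Thouless line}

The curve $\cA=1$ is the line of Sharma and Young. With $k\ge0$ as a parameter, it is given explicitly by
\[
\frac1{\beta^{2}}=\frac1n\,\E\,\alpha\big(\sqrt k\,|z|\big),\qquad
h^2=\frac{k}{\beta^2}-\frac1n\,\E\,\ell\big(\sqrt k\,|z|\big)^2 .
\]
Our main result identifies it as the phase boundary. We write $\langle\cdot\rangle_N$ for the Gibbs expectation over two independent replicas.

\begin{theorem}\label{thm:main}
Let $n\ge2$, $\beta>0$ and $h\ge0$.
\begin{enumerate}
\item If $h\ge h_{AT}(\beta)$, then $\lim_{N\to\infty}F_N=\cP(q)$. In this regime both overlaps concentrate:
\begin{equation}\label{eq:conc}
\lim_{N\to\infty}\E\big\langle\|Q_N-1/n\|_2^2\big\rangle_N=0,\qquad
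\lim_{N\to\infty}\E\big\langle\|R_N-q\|_2^2\big\rangle_N=0 .
\end{equation}
\item If $h<h_{AT}(\beta)$, then replica symmetry is broken: $\limsup_{N\to\infty}F_N<\cP(q)$.
\end{enumerate}
\end{theorem}

In particular, the zero-field transition occurs at $\beta=n$ for every $n$. The dichotomy persists for the ground-state energy
\[
e_N\coloneqq\frac1N\,\E\max_{\bs}\Big(U(\bs)+h\sum_{i=1}^N g_i\cdot\sigma_i\Big).
\]

\begin{theorem}\label{thm:gs}
Let $e_{RS}\coloneqq\sqrt{h^2+1/n}\;\E|z|$. If $h\ge h_c$, then $\lim_{N\to\infty}e_N=e_{RS}$. If $h<h_c$, then $\limsup_{N\to\infty}e_N<e_{RS}$.
\end{theorem}

Thus the Heisenberg glass has a zero-temperature transition at $h_c=1/\sqrt3$, while the XY ground state breaks replica symmetry in every field. We make no claim about the type of symmetry breaking below the line, or about uniform fields.

The proofs have three ingredients.
\begin{enumerate}
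\item A single-spin inequality shows that no anisotropic self-overlap reaches the replica-symmetric pressure (Section~\ref{sec:upper}).
\item A conditional second moment analysis via a Hopfield model gives the matching lower bound up to and on the line (Section~\ref{sec:lower}).
\item A Toninelli argument at the isotropic self-overlap gives the instability (Section~\ref{sec:ton}).
\end{enumerate}

\subsection{Self-overlap-constrained pressure}

The self-overlap takes values in the compact set $\cD\coloneqq\{Q\ge0\mid\tr Q=1\}$. Let $Z_{N,\varepsilon}(Q)$ be the integral \eqref{eq:Z} restricted to $\|Q_N-Q\|_2<\varepsilon$, and set
\[
F(Q)\coloneqq\lim_{\varepsilon\downarrow0}\limsup_{N\to\infty}\frac1N\,\E\ln Z_{N,\varepsilon}(Q).
\]
This function is upper semicontinuous. A finite cover of $\cD$ and Gaussian concentration give
\begin{equation}\label{eq:cover}
\limsup_{N\to\infty}F_N\le\max_{Q\in\cD}F(Q),
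\end{equation}
as in \cite[Lemma 3]{Pan18}. The same argument applies to any closed subset of $\cD$.

We use two forms of Guerra's bound \cite{Gue03}. For matrices $K,w\ge0$, put
\[
\Theta(K,w)\coloneqq\E\ln\int\exp\big(\sqrt K z\cdot s-s\cdot ws\big)\,\omega(ds).
\]

\begin{prop}\label{prop:guerra}
Let $Q\in\cD$.
\begin{enumerate}
\item For all $K,w\ge0$, and with $p\coloneqq\beta^{-2}K-h^2$,
\begin{equation}\label{eq:G0}
F(Q)\le\Theta(K,w)+\tr wQ+\frac{\beta^2}4\|Q-p\|_2^2 .
\end{equation}
\item Let $0\le p_1\le p_2\le Q$ be matrices, let $\zeta\in(0,1)$, and put $v\coloneqq\beta\sqrt{h^2+p_1}\,z+\beta\sqrt{p_2-p_1}\,z'$. With $\E'$ the expectation over $z'$,
\begin{equation}\label{eq:G1}
\begin{split}
F(Q)\le{}&\frac1\zeta\,\E\ln\E'\Big(\int e^{v\cdot s+\frac{\beta^2}2s\cdot(Q-p_2)s}\,\omega(ds)\Big)^{\zeta}\\
&-\frac{\beta^2}4\big(\|Q\|_2^2-\|p_2\|_2^2\big)-\frac{\zeta\beta^2}4\big(\|p_2\|_2^2-\|p_1\|_2^2\big).
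\end{split}
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
The second item is \cite[Lemma 2]{Pan18} with cascade parameters $0,\zeta,1$, matrices $p_1,p_2,Q$ and no Lagrange multiplier. The external field is left unchanged during that interpolation.

In the first item $p$ need not be non-negative, which will matter below. In $Z_{N,\varepsilon}(Q)$, multiply the exponent by $\sqrt t$ and add $\sqrt{1-t}\sum_i\sqrt Kz_i\cdot\sigma_i$, with independent copies $z_i$ of $z$. By Gaussian integration by parts, the $t$-derivative of the resulting pressure is
\[
\frac{\beta^2}4\,\E\big\langle\|Q_N-p\|_2^2-\|R_N-p\|_2^2\big\rangle\le\frac{\beta^2}4\big(\|Q-p\|_2+\varepsilon\big)^2 .
\]
At $t=0$, bound the indicator of the constraint by $\exp\big(N\tr w(Q-Q_N)+N\varepsilon\|w\|_2\big)$. The integral then factorizes, and $\varepsilon\downarrow0$ gives \eqref{eq:G0}.
\end{proof}

The two main estimates are the following. The first holds on both sides of the line.

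\begin{theorem}\label{thm:upper}
For all $\beta>0$, $h\ge0$ and $Q\in\cD$, one has $F(Q)\le\cP(q)$. The inequality is strict if $Q\ne1/n$.
\end{theorem}

\begin{theorem}\label{thm:lower}
If $\cA\le1$, then $\liminf_{N\to\infty}F_N\ge\cP(q)$.
\end{theorem}

\section{Concavity and the exclusion of anisotropic self-overlaps}\label{sec:upper}

If all eigenvalues of $Q$ are at least $\chi-h^2$, one can take $p=Q-\chi$ and $w=0$ in \eqref{eq:G0}. Theorem~\ref{thm:upper} then follows from Lemma~\ref{lem:ell} and Jensen's inequality. Smaller eigenvalues would require a field of negative variance. In those directions we use a hard-axis anisotropy $w$ instead.

\subsection{A spin with hard axes}

The next lemma combines an inequality of Ginibre type \cite{Gin70} with a local Ward identity \cite{AS80}.

\begin{lemma}\label{lem:corr}
Let $w=\operatorname{diag}(0,w_2,\dots,w_n)\ge0$ and $r\ge0$. Let $\langle\cdot\rangle_r$ be the expectation for the probability measure proportional to $e^{rs_1-s\cdot ws}\omega(ds)$. Then for all $a\ge2$,
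\begin{align}
\frac{d}{dr}\langle s_a^2\rangle_r&=\langle s_1s_a^2\rangle_r-\langle s_1\rangle_r\langle s_a^2\rangle_r\le0,\label{eq:neg}\\
\langle s_1\rangle_r&=r\,\langle s_a^2\rangle_r+2w_a\langle s_1s_a^2\rangle_r .\label{eq:ward}
\end{align}
\end{lemma}

\begin{proof}
We prove \eqref{eq:neg} by induction on the dimension. It is void in dimension one. Given $s_a$, the remaining coordinates are $\rho s'$, where $\rho^2=1-s_a^2$. The unit vector $s'\in\R^{n-1}$ has density proportional to $\exp(\rho rs_1'-\rho^2\sum_{b\ne a}w_b{s'_b}^2)$. The mean of $s_1'$ is non-negative, and its $\rho$-derivative is
\[
r\operatorname{Var}(s_1')-2\rho\sum_{b\ne1,a}w_b\operatorname{Cov}(s_1',{s'_b}^2).
\]
This is non-negative by the induction hypothesis. Hence the conditional mean of $s_1$ is a non-increasing function of $s_a^2$, which gives \eqref{eq:neg}.

For \eqref{eq:ward}, apply the rotation generator $s_1\partial_a-s_a\partial_1$ to $s_ae^{rs_1-s\cdot ws}$. The result integrates to zero against $\omega$.
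\end{proof}

\subsection{The single-spin inequality}

\begin{prop}\label{prop:aniso}
Let $K,w\ge0$ satisfy $Kw=0$ and $\tr(K-2w)=nk$. Then
\[
\Theta(K,w)-\beta^{-2}\|w\|_2^2\le\Theta(k,0),
\]
with equality only if $w=0$ and $K=k$.
\end{prop}

\begin{proof}
\emph{The case $w=0$.} We have $|\sqrt Kz|^2=z\cdot Kz$. By Lemma~\ref{lem:ell}, $K\mapsto\Theta(K,0)$ is therefore strictly concave. It is invariant under orthogonal conjugation, and averaging over the group gives the claim.

\emph{Averaging the field.} Let $w\ne0$, so that $K\neq0$. Choose a basis in which both matrices are diagonal and the range of $K$ is spanned by the first $d\ge1$ vectors. Let $\Pi$ be the projection onto this range. Then $w_a=0$ for $a\le d$, and $\Theta(K,w)=\E f(z\cdot Kz)$ with
\[
f(r^2)\coloneqq\ln\int e^{rs_1-s\cdot ws}\,\omega(ds).
\]
If $d\ge2$, then \eqref{eq:ward} gives $2f'(r^2)=\langle s_2^2\rangle_r$, so $f$ is concave by \eqref{eq:neg}. Averaging over $O(d)$ shows that $\Theta(K,w)$ does not decrease if $K$ is replaced by $d^{-1}(\tr K)\Pi$. For $d=1$ this replacement changes nothing.

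\emph{Removing the anisotropy.} For $t\in[0,1]$, set
\[
\kappa_t\coloneqq\frac{nk+2t\tr w}{d},\qquad \varphi(t)\coloneqq\Theta(\kappa_t\Pi,tw)-\beta^{-2}t^2\|w\|_2^2 .
\]
The first case gives $\varphi(0)\le\Theta(k,0)$. It therefore suffices to prove $\varphi'(t)<0$ for $t\in(0,1)$.

Fix such a $t$. Let $r\coloneqq\sqrt{\kappa_t}\,|\Pi z|$, let $\langle\cdot\rangle_r$ refer to the anisotropy $tw$, and put $M(r)\coloneqq\langle s_1\rangle_r$. We introduce the averaged susceptibilities
\[
x\coloneqq\frac{\E[rM(r)]}{\E[r^2]}>0,\qquad x_a\coloneqq\E\langle s_a^2\rangle_r\quad(a>d).
\]
Since $\E[r^2]=d\kappa_t$, differentiation gives
\begin{equation}\label{eq:phi}
\varphi'(t)=\sum_{a>d}w_a\big(x-x_a-2tw_a\beta^{-2}\big).
\end{equation}

By Lemma~\ref{lem:corr},
\[
rM(r)\le\langle s_a^2\rangle_r\,\big(r^2+2tw_a\,rM(r)\big).
\]
The first factor on the right is non-increasing in $r$, and the second is increasing. The expectation of their product is thus at most the product of their expectations. This yields
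\begin{equation}\label{eq:xa}
x_a\ge\frac{x}{1+2tw_ax}.
\end{equation}

Next we show that $\beta x\le1$. Consider the spin in the field $\sqrt{\kappa_t}\,\Pi z$. Its mean has length $M(r)$ and lies in the range of $\Pi$. By Gaussian integration by parts, the expected variances of its first $d$ coordinates add up to $\E[rM]/\kappa_t=dx$. Since $|s|=1$, the Cauchy--Schwarz inequality gives
\[
1=\E[M^2]+dx+\sum_{a>d}x_a\ge x^2d\kappa_t+dx+\sum_{a>d}x_a .
\]
Suppose $\beta x>1$. Then \eqref{eq:xa} implies $x_a\ge(\beta+2tw_a)^{-1}\ge\beta^{-1}-2tw_a\beta^{-2}$, and hence
\[
1>\frac{nk+2t\tr w}{\beta^2}+\frac n\beta-\frac{2t\tr w}{\beta^2}=n(h^2+q)+\frac n\beta\ge nq+n\chi=1 .
\]
The last inequality is from \eqref{eq:fix}. This contradiction proves $\beta x\le1$.

Whenever $w_a>0$, the bound \eqref{eq:xa} now gives $x-x_a<2tw_ax^2\le2tw_a\beta^{-2}$. Hence \eqref{eq:phi} is negative.
\end{proof}

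\subsection{Proof of Theorem~\ref{thm:upper}}

The matrix $X\coloneqq\beta^2(Q-\chi+h^2)$ has trace $nk$. Write $X=K-2w$, where $K$ and $2w$ are its positive and negative parts. In \eqref{eq:G0} we then have
\[
Q-p=\chi-2\beta^{-2}w,\qquad \tr wQ=(\chi-h^2)\tr w-2\beta^{-2}\|w\|_2^2 .
\]
Consequently,
\[
F(Q)\le\Theta(K,w)-\beta^{-2}\|w\|_2^2-h^2\tr w+\frac{n\beta^2\chi^2}4\le\Theta(k,0)+\frac{n\beta^2\chi^2}4=\cP(q).
\]
By Proposition~\ref{prop:aniso}, equality requires $X=k$, that is, $Q=1/n$. \qed

\section{Conditional second moment analysis via a Hopfield model}\label{sec:lower}

In this section we assume $\cA\le1$.

\subsection{Strategy for a proof of Theorem~\ref{thm:lower}}

As in Bolthausen's proof for Ising spins \cite{Bo19}, we will center the spins at an approximate solution of the Thouless--Anderson--Palmer equations. This leaves a glass without external field, in which the a priori measures depend on the site.

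Let $v_1,\dots,v_N\in\R^n$ be deterministic vectors, which may depend on $N$, whose empirical distribution converges weakly to the law of $V$. Put $\bmu\coloneqq\bigotimes_i\mu_{v_i}$ and $\tau_i\coloneqq\sigma_i-m(v_i)$, so that $|\tau_i|\le2$. The self-overlap-corrected partition function of a set $\cS$ is
\[
W(\cS)\coloneqq\int_{\cS}L(\bt)\,\bmu(d\bs),\qquad
L(\bt)\coloneqq\exp\Big(\beta U(\bt)-\frac{N\beta^2}4\|Q_N[\bt]\|_2^2\Big).
\]
It has mean $\bmu(\cS)$.

\begin{prop}\label{prop:centered}
If $\cS_N$ are deterministic sets with $\bmu(\cS_N)\to1$, then
\[
\liminf_{N\to\infty}\frac1N\,\E\ln W(\cS_N)\ge0 .
\]
\end{prop}

Weighting the disorder by $L(\bt^*)$ shifts $J$ by $\beta\bt^*\bt^{*T}/N$. This turns the unrestricted partition function into
\begin{equation}\label{eq:hop}
W^*(\bt^*)\coloneqq\int L(\bt)\exp\Big(\frac{N\beta^2}2\|R_N[\bt,\bt^*]\|_2^2\Big)\,\bmu(d\bs).
\end{equation}
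The average of \eqref{eq:hop} over $J$ is a Hopfield model whose $n$ patterns are the columns of the frozen replica $\bt^*$. It is the analogue of the model analyzed in \cite[Sec.~4]{MW26}.

For biased Ising spins, the second moment that results from this average has not reached the AT line \cite{BY22}, and it provably fails to do so in a toy model \cite{BS24}. We therefore keep the factor $L(\bt)$ and average only after taking the logarithm. This is the planting method \cite{ACO08}. Our estimate of \eqref{eq:hop} is a matrix version of an argument of El Alaoui and Krzakala \cite{EK18}.

\subsection{The Hopfield model of a frozen replica}

Let $\gamma$ be the law of $z$, and let $D(\cdot\,\|\,\cdot)$ denote relative entropy. For a matrix $p\ge0$, let $\mathsf P_{v,p}$ be the law of
\[
y=z+\beta\sqrt p\,\tau,\qquad\text{where }\tau=\sigma-m(v)\text{ and }\sigma\sim\mu_v .
\]
The function $\psi_v(p)\coloneqq D(\mathsf P_{v,p}\|\gamma)$ is bounded and continuous in $v$. We set $\psi(p)\coloneqq\E\,\psi_V(p)$.

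\begin{lemma}\label{lem:psi}
For all $p\ge0$, one has $\psi(p)\le\frac{\beta^2}4\|p\|_2^2$.
\end{lemma}

\begin{proof}
Take $v=V$ random. In terms of the conditional mutual information,
\[
\psi(p)=\frac{\beta^2}2\,\chi\tr p-I(\tau;y\mid V).
\]
Hence $\psi(p)-\frac{\beta^2}4\|p\|_2^2$ attains its maximum, and it vanishes at $p=0$. Suppose that $p\ne0$ is a maximizer. Let $e$ be a unit eigenvector for its largest eigenvalue $s>0$. By the I-MMSE identity \cite{GSV05}, the derivative of $\psi$ in this eigenvalue is $\frac{\beta^2}2\E\big[\E[e\cdot\tau\mid V,y]^2\big]$. Stationarity therefore means
\begin{equation}\label{eq:stat}
s=\E\big[\E[e\cdot\tau\mid V,y]^2\big].
\end{equation}

Since $p\le s$, the observation $y$ can be generated from the observation with the scalar matrix $s$ and independent noise. Passing to the latter can only increase the right side of \eqref{eq:stat}. Given $V$, that observation is equivalent to $Y_t\coloneqq V+t\sigma+B_t$ at $t=\beta^2s$, where $B$ is a Brownian motion in $\R^n$.

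Because $|\sigma|=1$, the law of $\sigma$ given $(Y_u)_{u\le t}$ is $\mu_{Y_t}$. As in stochastic localization \cite{El13}, $m(Y_t)$ is a martingale with $dm(Y_t)=C(Y_t)\,d\widetilde B_t$ for a Brownian motion $\widetilde B$. Rotation invariance thus gives
\begin{equation}\label{eq:loc}
s\le\frac1n\,\E\big|m(Y_{\beta^2s})-m(V)\big|^2=\frac1n\int_0^{\beta^2s}\E\,\alpha(|Y_t|)\,dt .
\end{equation}

Given $V$, the law of $Y_t$ is that of $V+B_t$ weighted by $e^{\Lambda(\cdot)}$ and normalized. The weight increases with the radius, while $\alpha$ decreases. Hence, for $t>0$,
\[
\E\,\alpha(|Y_t|)\le\E\,\alpha(|V+B_t|)=\E\,\alpha\big(\sqrt{k+t}\,|z|\big)<\E\,\alpha(|V|).
\]
Then \eqref{eq:loc} gives $s<\cA s\le s$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:hop}
If $\bs^*\sim\bmu$ is independent of $J$, then $\limsup_{N\to\infty}N^{-1}\E\ln W^*(\bt^*)\le0$.
\end{lemma}

\begin{proof}
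Fix $\varepsilon>0$. Cover the ball $\|R\|_2\le4$ by finitely many balls of radius $\varepsilon$. On the ball with center $R_0$,
\[
\|R\|_2^2\le2\tr R_0^TR-\|R_0\|_2^2+\varepsilon^2 .
\]
Therefore
\[
W^*(\bt^*)\le\sum_{R_0}e^{N\beta^2(\varepsilon^2-\|R_0\|_2^2)/2}\,W_{R_0},\qquad
W_{R_0}\coloneqq\int L(\bt)\,e^{\beta^2\sum_i\tau_i\cdot R_0\tau_i^*}\,\bmu(d\bs).
\]
By the Gaussian Poincar\'e and Efron--Stein inequalities, each $\ln W_{R_0}$ has variance $O(N)$. It thus suffices to bound the expectations separately.

Write $R_0=pO$ with $p\ge0$ and $O$ orthogonal. At fixed $\bt^*$, interpolate between $\ln L(\bt)$ and
\[
\sum_i\Big(\beta\sqrt p\,z_i\cdot\tau_i-\frac{\beta^2}2\tau_i\cdot p\tau_i\Big),
\]
scaling the Gaussian terms by $\sqrt t$, $\sqrt{1-t}$ and the deterministic terms by $t$, $1-t$. The self-overlaps cancel in the derivative of the pressure, which equals $\frac{\beta^2}4\big(\|p\|_2^2-\E\langle\|R_N-p\|_2^2\rangle\big)$. Hence
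\[
\E\ln W_{R_0}\le\frac{N\beta^2}4\|p\|_2^2+\sum_{i=1}^N\E\ln\frac{d\mathsf P_{v_i,p}}{d\gamma}(y_i),
\qquad y_i\coloneqq z_i+\beta\sqrt p\,O\tau_i^* .
\]
Let $\mathsf P_i$ be the law of $y_i$. The $i$th summand equals $D(\mathsf P_i\|\gamma)-D(\mathsf P_i\|\mathsf P_{v_i,p})$, which is at most $D(\mathsf P_i\|\gamma)$. The vector $O^Ty_i$ has law $\mathsf P_{v_i,p'}$ with $p'\coloneqq O^TpO$. So $D(\mathsf P_i\|\gamma)=\psi_{v_i}(p')$. Since $\|p'\|_2=\|p\|_2=\|R_0\|_2$, Lemma~\ref{lem:psi} gives
\[
\limsup_{N\to\infty}\frac1N\,\E\ln W_{R_0}-\frac{\beta^2}2\|R_0\|_2^2\le\psi(p')-\frac{\beta^2}4\|p'\|_2^2\le0 .
\]
Letting $\varepsilon\downarrow0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:centered}]
The variable $\overline W\coloneqq W(\cS_N)/\bmu(\cS_N)$ is a probability density with respect to the law of $J$. By the shift leading to \eqref{eq:hop}, its relative entropy satisfies
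\[
0\le D_N\coloneqq\E\big[\overline W\ln\overline W\big]\le\frac1{\bmu(\cS_N)}\int_{\cS_N}\E_J\ln W^*(\bt^*)\,\bmu(d\bs^*)-\ln\bmu(\cS_N).
\]
The integrand is $O(N)$ uniformly in $\bt^*$, and $\bmu(\cS_N)\to1$. Lemma~\ref{lem:hop} therefore implies $D_N=o(N)$.

The variance of $\beta U(\bt)$ is at most $8\beta^2N$. By Gaussian concentration, $\ln\overline W$ is sub-Gaussian with this variance proxy. The entropy inequality then gives
\[
\E\big[\overline W\ln\overline W\big]-\E\ln\overline W\le4\beta\sqrt{ND_N}.
\]
Hence $\E\ln\overline W\ge-o(N)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

\emph{The iteration.} Let $\bg$ be the $N\times n$ matrix of fields, and let $\bg'$ be an independent copy. Following \cite{Bo14}, define
\[
\bv^0\coloneqq\beta h\bg+\beta\sqrt q\,\bg',\qquad \bm^j\coloneqq m(\bv^j),\qquad
\bv^{j+1}\coloneqq\beta h\bg+\beta J\bm^j-\beta^2\chi\,\bm^{j-1},
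\]
where $m$ acts on each row and $\bm^{-1}\coloneqq0$. If $q=0$, all these matrices vanish.

We use the state evolution theorem for vector-valued iterations with Lipschitz nonlinearities \cite{JM13,FVRS22}. For each fixed $j$, the empirical distribution of the rows of $(\bg,\bv^0,\dots,\bv^j)$ converges in probability, in the quadratic Wasserstein distance, to the law of $(G,V^0,\dots,V^j)$. Here $G$ is standard Gaussian and $V^j=\beta hG+\xi^j$. The $\xi^j$ are centered, jointly Gaussian and independent of $G$. The vector $\xi^0$ has covariance $\beta^2q$ and is independent of the others, and
\[
\E\,\xi^{j+1}(\xi^{l+1})^T=\beta^2\,\E\,m(V^j)m(V^l)^T .
\]
By \eqref{eq:fix} and induction, every $V^j$ has the law of $V$. In particular, $\chi=\E\,C(V^j)$ is the Onsager coefficient that the theorem requires. Moreover,
\[
\E\,\xi^j(\xi^{j+1})^T=\beta^2c_j,\qquad c_0=0,\qquad c_{j+1}=\Upsilon(c_j).
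\]
Since $\cA\le1$, Lemma~\ref{lem:RS} gives $c<\Upsilon(c)\le q$ for $c\in[0,q)$. Hence $c_j\to q$.

\emph{Centering.} Fix $j\ge1$. Write $\bv=\bv^j$ and $\bm=\bm^j$, and define $\bmu$ and $\bt$ from the rows of $\bv$. With $(\cdot,\cdot)$ the Hilbert--Schmidt scalar product, we have the identity
\begin{equation}\label{eq:center}
Z_N=e^{T_N}\int e^{(\bu,\bt)+\beta U(\bt)}\,\bmu(d\bs),
\end{equation}
where
\[
\bu\coloneqq\beta J\bm+\beta h\bg-\bv,\qquad
T_N\coloneqq\beta U(\bm)+(\beta h\bg-\bv,\bm)+\sum_i\Lambda(v_i).
\]
We substitute $\beta J\bm=\bv^{j+1}-\beta h\bg+\beta^2\chi\bm^{j-1}$. State evolution then shows that $\|\bu\|_2^2/N$ converges. Together with Gaussian integration by parts, it also gives
\[
\frac{\beta U(\bm)}N\to\frac12\,\E\,m(V^j)\cdot\big(\xi^{j+1}+\beta^2\chi\,m(V^{j-1})\big)=n\beta^2\chi c_j,\qquad
\frac{(\beta h\bg-\bv,\bm)}N\to-n\beta^2\chi q .
\]
Thus, in probability,
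\begin{equation}\label{eq:T}
T_N/N\to\E\,\Lambda(V)-n\beta^2\chi\,(q-c_j).
\end{equation}

\emph{Conditioning.} Let $\mathcal F$ be generated by $\bg,\bg',J\bm^0,\dots,J\bm^j$. Let $\Pi$ project $\R^N$ onto the span of the columns of $\bm^0,\dots,\bm^j$. Its rank is at most $n(j+1)$. Each $\bm^l$ is determined by $\bg,\bg'$ and the preceding products. By Gaussian conditioning, $\Pi^\perp J\Pi^\perp$ is therefore, given $\mathcal F$, distributed as the compression of a GOE matrix. Filling in the other blocks independently, we obtain a GOE matrix $J'$ that is independent of $\mathcal F$ and satisfies $\Pi^\perp(J-J')\Pi^\perp=0$.

Let $\cS_N$ be the $\mathcal F$-measurable set of configurations with
\[
\|\Pi\bt\|_2\le N^{1/4},\qquad|(\bu,\bt)|\le N^{3/4},\qquad
\Big\|Q_N[\bt]-\frac1N\sum_iC(v_i)\Big\|_2\le N^{-1/4}.
\]
Under $\bmu$, the $\tau_i$ are independent, centered and bounded. The three left sides hence have second moments $O(1)$, $O(\|\bu\|_2^2)$ and $O(1/N)$. So $\bmu(\cS_N)\to1$ in probability.

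On $\cS_N$, replacing $J$ by $J'$ changes $U(\bt)$ by at most $2N^{3/4}\|J-J'\|$. Also, $N^{-1}\sum_iC(v_i)\to\chi$. Let $W'$ denote $W$ built from $J'$. Then \eqref{eq:center} yields
\[
\frac1N\ln Z_N\ge\frac{T_N}N+\frac{n\beta^2\chi^2}4+\frac1N\ln W'(\cS_N)-o(1)
\]
in probability. Every subsequence has a further subsequence along which the hypotheses of Proposition~\ref{prop:centered} hold almost surely. We apply that proposition conditionally on $\mathcal F$. Both $N^{-1}\ln W'(\cS_N)$ and $N^{-1}\ln Z_N$ concentrate, so \eqref{eq:T} gives
\[
\liminf_{N\to\infty}F_N\ge\cP(q)-n\beta^2\chi\,(q-c_j).
\]
Letting $j\to\infty$ completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:main} -- Part 1}

The convergence $F_N\to\cP(q)$ follows from \eqref{eq:cover} and Theorems~\ref{thm:upper} and~\ref{thm:lower}. For $\delta>0$, the maximum of $F$ over $\|Q-1/n\|_2\ge\delta$ is strictly smaller than $\cP(q)$. By Gaussian concentration, this set of self-overlaps has exponentially small expected Gibbs mass. This proves the first limit in \eqref{eq:conc}.

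For the second limit, regard $F_N$ as a convex function of $\beta$ and $\eta\coloneqq\beta h$, and keep the number $q$ fixed. By Theorem~\ref{thm:upper}, $\limsup F_N$ is bounded everywhere by \eqref{eq:RS} evaluated at $x=q$. At the given parameters, $F_N$ converges to this differentiable bound. Convexity then implies that the partial derivatives converge at that point. Gaussian integration by parts turns this into
\[
\frac\beta2\,\E\big\langle\|Q_N\|_2^2-\|R_N\|_2^2\big\rangle_N\to\frac\beta2\Big(\frac1n-nq^2\Big),\qquad
\eta\,\big(1-\E\langle\tr R_N\rangle_N\big)\to\eta\,(1-nq).
\]
Hence $\E\langle\|R_N\|_2^2\rangle_N\to nq^2$. If $h>0$, then also $\E\langle\tr R_N\rangle_N\to nq$. If $h=0$, then $q=0$. In both cases the second limit in \eqref{eq:conc} follows. \qed

\section{Toninelli argument and the ground state}\label{sec:ton}

Toninelli \cite{Ton02} perturbs the replica-symmetric solution at the cascade parameter $\zeta=1$. We perturb at $\zeta=0$, since this also works at zero temperature.

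\subsection{Proof of Theorem~\ref{thm:main} -- Part 2}

Let $\cA>1$. Then $q>0$, since $q=0$ would give $\cA=\beta^2/n^2\le1$. With $Q=1/n$, $p_1=c$ and $p_2=q$, the right side of \eqref{eq:G1} is
\[
\cP(\zeta,c)\coloneqq\frac1\zeta\,\E\ln\E'e^{\zeta\Lambda(v)}+\frac{n\beta^2}4\big(\chi^2-\zeta(q^2-c^2)\big).
\]
It tends to $\cP(q)$ as $\zeta\downarrow0$. Its derivative in $\zeta$ at zero is
\begin{equation}\label{eq:dzeta}
\frac12\big(\E\,\Lambda(V)^2-\E\,\Lambda(V)\Lambda(V_c)\big)-\frac{n\beta^2}4(q^2-c^2)
=\frac{n\beta^2}2\int_c^q\big(\Upsilon(u)-u\big)\,du .
\end{equation}
Here we used $\frac{d}{dc}\E\,\Lambda(V)\Lambda(V_c)=n\beta^2\Upsilon(c)$, which is Gaussian integration by parts.

Since $\Upsilon(q)=q$ and $\Upsilon'(q)>1$, the integral is negative for $c$ slightly below $q$. Hence $F(1/n)<\cP(q)$. By Theorem~\ref{thm:upper}, $F(Q)<\cP(q)$ at all other points as well. The upper semicontinuous function $F$ attains its maximum, so \eqref{eq:cover} finishes the proof. \qed

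\subsection{Proof of Theorem~\ref{thm:gs}}

Moving every spin by at most $\delta$ changes the energy by at most $\delta\big(N\|J\|+h\sum_i|g_i|\big)$. Restricting \eqref{eq:Z} to such a neighborhood of a ground state shows that
\begin{equation}\label{eq:zero}
\lim_{\beta\to\infty}\sup_N\big|e_N-F_N/\beta\big|=0 .
\end{equation}
Since $\chi\le1/\beta$ and $\Lambda(\beta v)/\beta\to|v|$, we also have $\cP(q)/\beta\to e_{RS}$.

If $h>h_c$, then $h\ge h_{AT}(\beta)$ for all large $\beta$. Theorem~\ref{thm:main} then gives $e_N\to e_{RS}$. The case $h=h_c<\infty$ follows because $e_N$ is Lipschitz in $h$, uniformly in $N$.

Now let $h<h_c$. For $y>0$ and $t\in[0,1]$, apply \eqref{eq:G1} with $p_1=tQ$, $p_2=Q$ and $\zeta=y/\beta$. Since $\Lambda(v)\le|v|$, this gives $F(Q)\le\beta\,\mathcal E_{y,t}(Q)$ for $\beta>y$, where
\[
\mathcal E_{y,t}(Q)\coloneqq\frac1y\,\E\ln\E'\exp\Big(y\,\big|\sqrt{h^2+tQ}\,z+\sqrt{(1-t)Q}\,z'\big|\Big)-\frac y4(1-t^2)\|Q\|_2^2 .
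\]
This function is continuous in $Q$ and does not depend on $\beta$. By \eqref{eq:cover} and \eqref{eq:zero},
\begin{equation}\label{eq:egs}
\limsup_{N\to\infty}e_N\le\max_{Q\in\cD}\min\big\{\mathcal E_{y,1}(Q),\,\mathcal E_{y,t}(Q)\big\}.
\end{equation}
By strict concavity of the square root, $\mathcal E_{y,1}(Q)=\E\sqrt{z\cdot(h^2+Q)z}$ is smaller than $e_{RS}$ unless $Q=1/n$.

At $Q=1/n$ we repeat the computation \eqref{eq:dzeta} with $|v|$ in place of $\Lambda(v)$. It gives
\[
\mathcal E_{y,t}(1/n)=e_{RS}+\frac{ny}2\int_{t/n}^{1/n}\big(\Upsilon_\infty(u)-u\big)\,du+o(y),\qquad y\downarrow0 .
\]
Here $\Upsilon_\infty$ is defined like $\Upsilon$, with $\beta=1$, $q=1/n$ and $m(v)$ replaced by $v/|v|$. We have $\Upsilon_\infty(1/n)=1/n$. By the Hermite expansion, the left derivative there is $1/n$ times the Gaussian Dirichlet energy of $v/|v|$, namely
\begin{equation}\label{eq:Ainf}
\cA_\infty\coloneqq\frac{n-1}{n}\,\frac{\E|z|^{-2}}{h^2+1/n}\in(0,\infty].
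\end{equation}
Now $\E|z|^{-2}=1/(n-2)$, which is infinite for $n=2$. So $\cA_\infty>1$ exactly when $h<h_c$. Choosing $t$ close to $1$ and then $y$ small gives $\mathcal E_{y,t}(1/n)<e_{RS}$. The maximum in \eqref{eq:egs} is therefore smaller than $e_{RS}$. \qed

\appendix
\section{Properties of the replica-symmetric solution}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:ell}]
Lemma~\ref{lem:corr} with $w=0$ shows that $\ell(r)/r=\langle s_2^2\rangle_r$ is positive and non-increasing. It is analytic and tends to zero, so it decreases strictly. The variance $\ell'$ is positive, and $|s|=1$ gives
\[
\ell'=1-(n-1)\,\ell/r-\ell^2 .
\]
Differentiating twice, we find
\[
\ell'''=-\Big(\frac{n-1}r+2\ell\Big)\ell''+\frac{2(n-1)}r\Big(\frac\ell r\Big)'-2(\ell')^2 .
\]
Thus $\ell'''<0$ at every positive zero of $\ell''$. Near the origin, $\ell(r)=r/n-r^3/(n^2(n+2))+O(r^5)$, so $\ell''<0$ there. At a first positive zero of $\ell''$ we would have $\ell'''\ge0$. Hence there is no such zero, and $\ell''<0$ on $(0,\infty)$. Finally, the derivative of $\Lambda$ with respect to $r^2$ is $\ell(r)/(2r)$.
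\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:RS}]
1. Put $\vartheta(u)\coloneqq n^{-1}\E\,\ell(\sqrt u\,|z|)^2<1/n$. By Lemma~\ref{lem:ell}, $\vartheta(u)/u$ decreases strictly from $n^{-2}$ to $0$. Gaussian integration by parts gives
\[
\cP'(x)=\frac{n\beta^2}2\big(x-\vartheta(u)\big),\qquad u=\beta^2(h^2+x).
\]
For $x>0$, this has the sign of $x/(h^2+x)-\beta^2\vartheta(u)/u$. That expression is strictly increasing in $x$ and positive at $x=1/n$. It is negative near $x=0$ unless $h=0$ and $\beta\le n$. This proves the claims about the minimizer, and $q=\vartheta(k)$.

The identity $\tr C=1-|m|^2$ and rotation invariance give $\E\,C(V)=\chi$. If $k>0$, then
\[
nk\chi=\E\,V\cdot m(V)\le n\sqrt{kq},
\]
so $\chi^2\le q/k\le\beta^{-2}$. If $k=0$, then $\beta\chi=\beta/n\le1$.

2. By the Hermite expansion, $\Upsilon$ is a power series in $(h^2+c)/(h^2+q)$ with non-negative coefficients. Since $m$ is bounded and not constant, some coefficient of degree at least two is positive. Gaussian integration by parts gives $\Upsilon'(c)=\beta^2n^{-1}\E\tr C(V)C(V_c)$.

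3. Fix $\beta$. The relation $\beta^2h^2=k\big(1-\beta^2\vartheta(k)/k\big)$ shows that $k$ is continuous, strictly increasing and unbounded as a function of $h$. Hence $\cA$ is continuous and decreases strictly to zero. At $h=0$ and $\beta\le n$, we have $\cA=\beta^2/n^2\le1$. At $h=0$ and $\beta>n$, we have $\Upsilon(0)=0$ and $\Upsilon(q)=q$, so strict convexity gives $\cA>1$. This yields $h_{AT}$.

As $\beta\to\infty$, the bound $\chi\le1/\beta$ gives $q\to1/n$. Concavity and $\ell(r)\to1$ imply $r\ell'(r)\to0$. Hence $r^2\alpha(r)\to n-1$, and $r^2\alpha(r)\le n$ for all $r$. Dominated convergence for $n\ge3$, and Fatou's lemma for $n=2$, show that $\cA\to\cA_\infty$ from \eqref{eq:Ainf}. The limit exceeds one for $h<h_c$ and is below one for $h>h_c$. Therefore $h_{AT}(\beta)\to h_c$.
\end{proof}

\end{document}
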